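\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\mathrm d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fM}{\mathfrak M}
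\newcommand{\oM}{\overline M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\an}[1]{\langle #1\rangle}

\begin{document}
\title{Fueter sections from bubbling of\\ $G_2$- and $\Spin(7)$-instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a 7-manifold with $G_2$-structures $\varphi_i\to\varphi$, and let $A_i$ be $G_2$-instantons on $(X,\varphi_i)$ with gauge group $\U(m)$ and bounded energy. Assume that the $A_i$ converge to a smooth instanton away from a compact associative 3-fold $Y$, along which their curvature blows up. Donaldson and Segal predicted that the bubbles then form a solution of the Fueter equation, a nonlinear Dirac equation for sections of a bundle of instanton moduli spaces over $Y$.

We prove this. After recentring and rescaling, a subsequence converges on almost every normal fibre to a nonzero, centred, H\"older continuous Fueter section of the bundle of Uhlenbeck spaces. The rank and the multiplicity are arbitrary, and nothing is assumed about transversality, torsion, or the rate of bubbling. The same holds for $\Spin(7)$-instantons bubbling along a Cayley 4-fold.

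In particular, in a torsion-free $G_2$-manifold, $\SU(2)$-instantons can bubble with multiplicity one along $Y$ only if $Y$ carries a twisted $\mathbb Z_2$-harmonic spinor.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s1}

Donaldson and Thomas \cite{DoTh} proposed to attach an invariant to a compact $G_2$-manifold by counting its $G_2$-instantons. For this the instantons must be given signs, and one must know how they can disappear when the $G_2$-structure varies. Joyce and Upmeier \cite{JoUp1,JoUp2} supplied the signs. This paper is about the second problem.

We treat dimensions 7 and 8 together. Let $X$ be a manifold of dimension $n=q+4$ with a $q$-form $\Om$ which is a $G_2$-structure ($q=3$) or a $\Spin(7)$-structure ($q=4$), possibly with torsion. A unitary connection $A$ is an \emph{instanton} if
\[
*(F_A\wedge\Om)=-F_A .
\]
An oriented $q$-dimensional submanifold $Y$ is \emph{calibrated} (associative or Cayley) if $\Om|_Y=\vol_Y$. By work of Uhlenbeck, Price, Nakajima and Tian \cite{Uhl1,Pri,Nak,Tia}, a sequence of instantons of bounded energy can degenerate in two ways. Energy can concentrate along a calibrated rectifiable set, and the limit can have singularities which are not removable. We study the first phenomenon, in the setting of Donaldson--Segal \cite[\S6]{DoSe} and Walpuski \cite{Wal1}.

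\begin{dfn}\label{d11}
Let $\Om_i\to\Om$ in $C^\infty_\loc(X)$, and let $Y\subset X$ be a compact, connected, embedded submanifold calibrated by $\Om$. Let $E_i,E\to X$ be Hermitian bundles of rank $m$, with smooth instantons $A_i,A$ for $\Om_i,\Om$. We say that $A_i$ \emph{bubbles along $Y$ with limit $A$} if:
\begin{itemize}
\item[(i)] $\int_X|F_{A_i}|^2$ is bounded;
\item[(ii)] $A_i\to A$ smoothly on compact subsets of $X\setminus Y$, after unitary identifications of $E_i$ with $E$ over an exhaustion of $X\setminus Y$;
\item[(iii)] the supremum of $|F_{A_i}|$ on a compact neighbourhood of $Y$ tends to infinity.
\end{itemize}
We do not require $X$ to be compact, so it may be any neighbourhood of $Y$.
\end{dfn}

Let $N$ be the normal bundle of $Y$. Write $\fM_k\to Y$ for the bundle whose fibre at $y$ is the Uhlenbeck space of ideal anti-self-dual connections of charge $k$ on $N_y\cong\R^4$, framed at infinity by $E_y$. The fibres are stratified hyperk\"ahler cones. The vertex $0$ is the flat connection with all $k$ units of charge at the origin. A section $u$ is \emph{centred} if the energy of each $u(y)$ has centre of mass $0$. The \emph{Fueter equation} is
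\begin{equation}\label{fueter}
\textstyle\sum_{j=1}^qI_j\nabla_ju+b_*u=0 .
\end{equation}
Here the $I_j$ are quaternions, $\nabla$ comes from the normal connection and $A|_Y$, and $b_*$ is a term of order zero which vanishes if $\Om$ is torsion-free. Precise definitions are in \S\ref{s3}.

Donaldson and Segal \cite[\S6]{DoSe}, and Haydys \cite{Hay1}, derived this equation from a formal adiabatic limit. For $q=3$ it has index zero and is invariant under dilation, so nonzero solutions should occur only on walls in the space of $G_2$-structures. The proposal to correct the count of $G_2$-instantons by terms from associative 3-folds \cite{DoSe,HaWa,DoWa} rests on the prediction that \emph{bubbling produces a Fueter section}. Walpuski \cite{Wal1,Wal2} proved gluing theorems in the opposite direction, starting from a smooth unobstructed Fueter section. The prediction itself is recorded as unproved in \cite{Hay2}, and we know of no later proof, even for $m=2$ and $k=1$. We prove it for all $m$ and $k$.

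\begin{thm}\label{main}
Suppose $A_i$ bubbles along $Y$ with limit $A$. After passing to a subsequence, there are an integer $k\ge1$, submanifolds $Y_i$ converging smoothly to $Y$, positive numbers $\la_i\to0$, and a section $u$ of $\fM_k$, with the following properties.
\begin{itemize}
\item[{\bf(a)}] \textup{(Neck estimate.)} For some $C,\rho>0$ independent of $i$, with $r=\dist(\cdot,Y_i)$,
\[
|F_{A_i}|\le C\bigl(1+\la_i^2r^{-4}\bigr)\qquad\text{where }\la_i\le r\le\rho .
\]
Also $|F_{A_i}|^2\vol\to|F_A|^2\vol+8\pi^2k\,\vol_Y$ as measures.
\item[{\bf(b)}] \textup{(Convergence.)} For almost every $y\in Y$, the restrictions of $A_i$ to the normal discs of $Y_i$ at $y$, magnified by $\la_i^{-1}$, converge to $u(y)$. That is, the energy densities converge weakly, and the connection forms in radial gauge converge in $L^2_\loc(N_y\setminus\{0\})$.
\item[{\bf(c)}] \textup{(Fueter equation.)} $u$ is of class $W^{1,2}$ and satisfies \eqref{fueter} almost everywhere.
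\item[{\bf(d)}] \textup{(Nontriviality.)} $u$ is centred, and is not identically $0$.
\item[{\bf(e)}] \textup{(Regularity.)} $u$ is H\"older continuous. It is smooth on the dense open set where it lies locally in a single stratum.
\end{itemize}
\end{thm}

\begin{rem}
{\bf(i)} Much of the content is in (d). Blowing up at one point of $Y$, as in \cite{Tia}, gives a bubble at a scale depending on the point. Here one scale $\la_i$ captures all the concentrating energy along the whole of $Y$, and the limit does not collapse to the vertex. Since $u$ is centred, it is not merely an infinitesimal deformation of $Y$. This holds even if $Y$ is obstructed, in which case $Y_i$ need not be calibrated.

{\bf(ii)} For $k\ge2$ some or all of the charge of $u(y)$ may be concentrated at points. These points then move as a multivalued infinitesimal deformation of $Y$. For $k=1$ this cannot happen away from the vertex: $u(y)$ is a smooth instanton wherever $u(y)\ne0$.

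{\bf(iii)} The theorem applies to any compact gauge group, by embedding it in $\U(m)$. It does not cover singular $Y$, or limits with non-removable singularities on $Y$. Nor do we prove that Fueter sections are absent for generic $\Om$. These questions must also be answered before an invariant can be defined.
\end{rem}

Theorem \ref{main} gives a compactness criterion which involves only data on $Y$.

\begin{cor}\label{c14}
Assume Definition \textup{\ref{d11}(i),(ii)}. If no $\fM_k$ has a nonzero, centred, H\"older continuous Fueter section, then the $F_{A_i}$ are uniformly bounded near $Y$, and a subsequence converges smoothly across $Y$ up to gauge.
\end{cor}

In the basic case considered by Donaldson and Segal, the equation is linear up to sign.

\begin{cor}\label{c15}
In Theorem \textup{\ref{main}}, let $\Om$ be a torsion-free $G_2$-structure, let the gauge group be $\SU(2)$, and suppose $k=1$. Let $\mathbb S$ be a spinor bundle of $Y$. Then $\operatorname{Re}(\mathbb S\otimes E|_Y)$ has a nonzero $\mathbb Z_2$-harmonic spinor in the sense of Taubes \textup{\cite{Tau2}}, whose zero set has Hausdorff dimension at most $1$. In particular, this case cannot occur if the Weitzenb\"ock endomorphism $\frac14\mathrm{scal}_Y+F_{A|_Y}\cdot{}$ is everywhere positive definite.
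\end{cor}

The closest earlier result is due to Li \cite{Li}. For $\SU(2)$ monopoles of large mass concentrating on a smooth calibrated submanifold of codimension three, he obtains, under a topological hypothesis, either a $W^{1,2}$ Fueter section or a multivalued harmonic form. Three ingredients of our proof also appear in his: a reference submanifold chosen by minimization, a reverse Poincar\'e inequality, and a continuity equation coming from a closed form. The first two go back to Almgren \cite{Alm} and Allard \cite{All}; see \cite{DHP} for Allard's method in the abelian Higgs model.

Instantons pose different difficulties. There is no mass to fix the size of the bubbles, $Y$ may be obstructed, and the energy of $A$ in a fixed tube swamps the quantities of order $\la_i^2$ which carry the Fueter equation. To separate the two we need the exact exponents in (a). In dimension four such neck estimates are classical \cite{Rad}. In higher dimensions Naber and Valtorta \cite{NaVa} proved that necks carry no energy in the limit.

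\subsubsection*{Outline of the paper}

Section \ref{s2} collects facts on instantons and calibrated submanifolds. Section \ref{s3} defines Fueter sections of $\fM_k$ and proves a regularity theorem for them. Section \ref{s4} proves Theorem \ref{main}, in four steps.
\begin{itemize}
\item[(A)] For $Y'$ near $Y$, let $\la$ be the largest distance from $Y'$ at which $r^2|F|$ is not small. We prove $|F|\le C(1+\la^2r^{-4})$ for $r\ge\la$. So the bubble can be cut off at $r=\la^{1/2}$, at a cost in energy of only $O(\la^2)$.
\item[(B)] From the closedness of $\tr(F\wedge F)$ we derive one weighted inequality. With different weights it bounds the energy in the directions along $Y$ above by $C\la^2$, bounds the second moment of the energy below by $c\la^2$, and gives a Bochner inequality.
\item[(C)] We choose $Y_i$ in the Kuranishi family of $Y$ so as nearly to minimize $\la$, and arrange that the limit is centred.
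\item[(D)] We pass to the limit in radial gauge and identify the derivative of $u$. The Bochner inequality and \S\ref{s3} then give regularity.
\end{itemize}

\section{Instantons and calibrated submanifolds}\label{s2}

We use the norm $|\xi|^2=-\tr\xi^2$ on $\mathfrak u(m)$, and write $\Delta=\tr\Hess$ on functions. Metrics identify vectors with covectors. The letters $C,c$ denote positive constants which are independent of $i$ and may change from line to line.

\subsection{Linear algebra}\label{s21}

The following facts are standard \cite{HaLa,McL,Wal1,Wal2}. The Lie algebra $\mathfrak g\subset\Lambda^2\R^n$ of $G_2$ or $\Spin(7)$ is the $(-1)$-eigenspace of $S\omega=*(\omega\wedge\Om)$. Let $H$ be a calibrated plane and $V=H^\perp$. Then $\mathfrak g=\mathfrak h\oplus\mathfrak m$, where
\[
\mathfrak h\subset\Lambda^2H\oplus\Lambda^2V,\qquad \mathfrak h\cap\Lambda^2V=\Lambda^2_-V,\qquad\mathfrak m\subset\Hom(H,V).
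\]
The space $\mathfrak m$ is tangent at $H$ to the manifold of calibrated planes. In a $G_2$- or $\Spin(7)$-frame adapted to the splitting, with $e_1,\dots,e_q$ spanning $H$, it is the kernel of
\[
\gamma:\Hom(H,V)\to V,\qquad\gamma(\sigma)=\textstyle\sum_jI_j\sigma(e_j),
\]
where $I_1,\dots,I_q$ are fixed orthonormal elements of the quaternion algebra $\HH=\R\oplus\Lambda^2_+V\subset\End V$. A change of adapted frame multiplies $\gamma$ on the left by a unit quaternion. Thus every $F\in\mathfrak g\otimes\mathfrak u(m)$ satisfies
\begin{equation}\label{alg1}
\textstyle\sum_jI_j(\iota_{e_j}F)|_V=0,\qquad |(F|_V)^+|\le C\,\bigl|F|_H\bigr| .
\end{equation}
For $\omega\in\Lambda^2_-V\otimes\mathfrak u(m)$, $v,w\in V$ and $I\in\HH$ we have
\begin{equation}\label{alg2}
\iota_{Iv}\omega=I\iota_v\omega,\qquad\an{\iota_v\omega,\iota_w\omega}=\tfrac12\an{v,w}|\omega|^2 .
\end{equation}

\subsection{The Kuranishi family}\label{s22}

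Let $W=\Hom(TY,N)/\mathfrak m$, which $\gamma$ identifies locally with $N$. Let $\Om'$ be near $\Om$, and let $v$ be a $C^1$-small section of $N$. Each tangent plane of the submanifold $Y_v=\exp(v)$ is the graph of a map $\sigma:H\to H^\perp$ over the nearest $\Om'$-calibrated plane $H$. We call the class of $\sigma$ modulo $\mathfrak m$ the \emph{defect} $\fe(\Om',v)$. We regard it as a section of $W$, using a smooth family of identifications extending the identity at $(\Om,0)$. Pointwise, the defect is a defining function for the calibrated planes in the Grassmannian.

Let $\nabla$ be any metric connection on $N$. Identify a neighbourhood of $Y$ with a disc bundle in $N$, with points $(y,x)$, and write $e_j$ also for the horizontal lifts of $e_j$. The calibrated plane nearest to the horizontal one is spanned by vectors $e_j+s(e_j)$, where $s(y,x)\in\Hom(T_yY,N_y)$ vanishes at $x=0$. Define $b\in\End N$ by
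\begin{equation}\label{defb}
\gamma(s)=-b(x)+O(|x|^2).
\end{equation}
Since $TY_v$ is spanned by the $e_j+\nabla_jv$, the linearization of $\fe(\Om,\cdot)$ at $0$ is the elliptic operator
\[
Dv=\gamma(\nabla v)+b(v).
\]
If $\Om$ is torsion-free and $\nabla$ is the normal connection then $b=0$, as in \cite{McL}. The implicit function theorem in $C^{1,1/2}$ and elliptic regularity give:

\begin{lem}\label{kur}
For large $i$ and small $\kappa\in\Ker D$ there is a unique small $v_i(\kappa)\in\kappa+(\Ker D)^\perp$ such that $\fe(\Om_i,v_i(\kappa))$ lies in the finite-dimensional space $(\im D)^\perp$. If $\kappa_i\to0$, then $v_i(\kappa_i)\to0$ in $C^\infty$, and the derivative of $v_i$ at $\kappa_i$ tends to the inclusion of $\Ker D$ in $C^1(Y,N)$.
\end{lem}

We write $Y_i(\kappa)=Y_{v_i(\kappa)}$.

\subsection{Basic estimates and the stress--energy tensor}

An instanton satisfies $\dd_AF=0$ and $\dd_A^*F=\pm*(F\wedge\dd\Om)$. We use the monotonicity formula and $\varepsilon$-regularity theorem of \cite{Pri,Nak,Tia}, which are proved with torsion in \cite{ChWe}.

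\begin{prop}\label{std}
There is $\varepsilon_0>0$ such that the following hold for instantons for structures near $\Om$, on small balls $B_\sigma$ centred near $Y$.
\begin{itemize}
\item[{\bf(i)}] $\sigma^{-q}\int_{B_\sigma}|F|^2\le C\int_X|F|^2$.
\item[{\bf(ii)}] If $\sigma^{-q}\int_{B_\sigma}|F|^2\le\varepsilon_0$, then $\sigma^{4+2l}|\nabla^lF|^2\le C_l\,\sigma^{-q}\int_{B_\sigma}|F|^2$ on $B_{\sigma/4}$ for all $l\ge0$.
\end{itemize}
\end{prop}

Put $\Theta=\tr(F\wedge F)$, a closed form with $\Om\wedge\Theta=|F|^2\vol$. The \emph{stress--energy tensor} is
\[
T(v,w)=|F|^2\an{v,w}-2\an{\iota_vF,\iota_wF}.
\]
It is symmetric, and satisfies $\tr T=q|F|^2$ and $T(v,v)\le|F|^2|v|^2$.

\begin{lem}\label{stress}
For smooth functions $h,\psi$ on $X$, with $h$ compactly supported near $Y$,
\[
\int\psi\,\dd(\iota_{\nabla h}\Om)\wedge\Theta=\int h\Bigl(\an{T,\Hess\psi}+O\bigl(|\nabla\psi||F|^2\bigr)\Bigr)\vol .
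\]
\end{lem}

\begin{proof}
Contracting the zero $(n+1)$-form $w\wedge\Om\wedge\Theta$ with $v$, and using $F\wedge\Om=-*F$, gives
\begin{equation}\label{Tform}
w\wedge\iota_v\Om\wedge\Theta=T(v,w)\vol .
\end{equation}
Hence $\dd(\iota_{\nabla\psi}\Om)\wedge\Theta=\bigl(\an{T,\Hess\psi}+O(|\nabla\psi||F|^2)\bigr)\vol$, the error coming from $\nabla\Om$. Now apply Stokes' theorem to $(\psi\,\iota_{\nabla h}\Om-h\,\iota_{\nabla\psi}\Om)\wedge\Theta$. By \eqref{Tform} the two cross terms are $\pm T(\nabla h,\nabla\psi)$, and they cancel.
\end{proof}

\section{Fueter sections}\label{s3}

\subsection{Ideal instantons on \texorpdfstring{$\R^4$}{R4}}

Let $M_l$ be the manifold of anti-self-dual $\U(m)$-connections of charge $l$ on $S^4=\R^4\cup\{\infty\}$, framed at $\infty$. Its tangent space at $A$ is the space $\mathcal H_A$ of $L^2$ 1-forms $v$ on $\R^4$ with $\dd_A^*v=\dd_A^+v=0$. These are $O(|x|^{-3})$, and $\mathcal H_A$ is preserved by $\HH$; see \cite{Tau1} and \cite[\S3]{Wal1}. So the $L^2$ projection $P$ onto $\mathcal H_A$ commutes with $\HH$.

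Let $\oM_k=\coprod_lM_l\times\mathrm{Sym}^{k-l}\R^4$, with the Uhlenbeck topology. A point $u=(A,\sum n_ax_a)$, with the $x_a$ distinct, has energy measure
\[
\mu_u=|F_A|^2\dd x+8\pi^2\textstyle\sum_an_a\delta_{x_a}.
\]
Fixing $l$ and the multiplicities $n_a$ defines a \emph{stratum}. Its tangent space is $T_u=\mathcal H_A\oplus\bigoplus_a\R^4$, which is an $\HH$-module with norm given by $\|v\|_{L^2}^2+4\pi^2\sum n_a|v_a|^2$. We need the ADHM construction \cite{ADHM} in the following form. The homeomorphism is in \cite[\S\S3.3--3.4]{DoKr}, and the metric statement is in \cite{Mac,KrNa}.

\begin{thm}\label{adhm}
There is a Euclidean $\HH$-module $\VV$ with an orthogonal $\HH$-linear action of $K=\U(k)$ such that $\oM_k$ is homeomorphic to $Z/K$, where
\begin{equation}\label{defZ}
Z=\{\Phi\in\VV:\an{\Phi,I\xi\Phi}=0\text{ for all }I\in\im\HH,\ \xi\in\mathfrak k\}.
\end{equation}
The homeomorphism commutes with dilations and is a hyperk\"ahler isometry on each stratum. In particular, if $u=[\Phi]$ then $T_u$ is an $\HH$-submodule of $\VV$ orthogonal to $\mathfrak k\Phi$.
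\end{thm}

On the lower strata the metric statement follows from that for $M_l$, since the data there are direct sums of data for $A$ and diagonal matrices with entries $x_a$. We give $\oM_k$ the distance of $\VV/K$, and put $|u|=|\Phi|$.

For $b\in\End\R^4$ define
\[
b_*u=\bigl(-P\iota_{b(x)}F_A,\,(b(x_a))_a\bigr)\in T_u .
\]
By \eqref{alg2}, $(Ib)_*=Ib_*$. For $b\in\mathfrak{so}(4)$ and $b=1$ these vector fields generate rotations and dilations. Since $\iota_xF_A\in\mathcal H_A$, computing the length of $1_*u$ on both sides of Theorem \ref{adhm} gives
\begin{equation}\label{moment}
|u|^2=\tfrac12\textstyle\int|x|^2\,\dd\mu_u,\qquad\text{and hence}\qquad|b_*u|\le|b||u| .
\end{equation}

\begin{dfn}\label{dF}
Let $U\subset\R^q$ be open. A bounded measurable map $u:U\to\oM_k$ is \emph{of class $W^{1,2}$} if there are measurable $\partial_ju(y)\in T_{u(y)}$ with $|\partial u|\in L^2$, such that $f\circ u$ has weak derivatives $\dd f(\partial_ju)$ for every smooth $K$-invariant function $f$ on $\VV$.

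The bundle $\fM_k\to Y$ is associated to the frame bundles of $N$ and $E|_Y$, with fibre $\oM_k$. It has a connection $\nabla$ induced by the connections $\nabla$ on $N$ and $B=A|_Y$ on $E|_Y$. A \emph{Fueter section} is a section which is $W^{1,2}$ in adapted local frames and satisfies \eqref{fueter} almost everywhere, with $b$ as in \eqref{defb}.
\end{dfn}

As $(Ib)_*=Ib_*$ and $b=D-\gamma\circ\nabla$, equation \eqref{fueter} does not depend on which metric connection is used on $N$.

\subsection{Radial gauge}

Let $u=(A,\sum n_ax_a)$. Transporting the framing inwards along rays gives a frame over $\R^4\setminus\{0\}$. Write $\alpha_u$ for the connection form of $A$ in this frame.

\begin{lem}\label{orth}
Let $\alpha=\alpha_u$. If $\xi/|x|$ and $\dd_\alpha\xi$ are in $L^2(\R^4\setminus\{0\})$, then $P\dd_\alpha\xi=0$. The derivative of $\alpha_u$ in the direction $(v,(v_a))\in T_u$ is $v+\dd_\alpha\xi$, for some $\xi$ with $\xi/|x|\in L^2$.
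\end{lem}

\begin{proof}
Pair $\dd_\alpha\xi$ with an element of $\mathcal H_A$ and integrate by parts, using cutoffs near $0$ and $\infty$ with gradient $O(|x|^{-1})$. The errors tend to zero by Cauchy--Schwarz. In the second statement, $\xi(x)$ is the integral of $v$ along the ray from $x$ to $\infty$, which is bounded and $O(|x|^{-2})$.
\end{proof}

\begin{lem}\label{radial}
Let $R_i\to\infty$. Consider smooth unitary connections on the balls $|x|\le R_i$, with connection forms $\alpha_i$ and curvatures $f_i$ in radially parallel unitary frames over $x\ne0$. Suppose that
\[
\textstyle\sup_{|x|=R_i}|x||\alpha_i|\to0,\qquad\|f_i\|_{L^2}\le C,\qquad|f_i|\le C|x|^{-4}\text{ for }|x|>1,
\]
and that the connections converge smoothly up to gauge, away from a finite set $\Sigma$, to an anti-self-dual connection $A$. Then a subsequence of $\alpha_i$ converges in $L^2_\loc(\R^4\setminus\{0\})$ to the radial form of $A$, for some framing of $A$.
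\end{lem}

\begin{proof}
In radial gauge,
\begin{equation}\label{radform}
\alpha_i(x)=-\int_1^{R_i/|x|}t\,\iota_xf_i(tx)\,\dd t+o(1)|x|^{-1}.
\end{equation}
Let $\Sigma'$ consist of $0$ and the segments from $0$ to $\Sigma$. Off $\Sigma'$ the $\alpha_i$ are locally bounded, so the gauge transformations to the convergent gauges are locally uniformly Lipschitz, and a subsequence of them converges. We obtain a radially parallel frame for $A$ off $\Sigma'$ in which $f_i\to f=F_A$ pointwise, and in which $A$ has the form $\alpha=-\int_1^\infty t\,\iota_xf(tx)\dd t=O(|x|^{-3})$.

By \cite{Uhl2}, $A$ extends over $S^4$. The radial frame of any framing has the same decay, so it differs from ours by a function of $x/|x|$ with zero derivative. Thus our frame comes from a framing.

Outside the $\delta$-neighbourhood of $\Sigma$, dominated convergence applies in \eqref{radform}. By Cauchy--Schwarz along rays, the part of $f_i-f$ inside this neighbourhood contributes $O(\delta^{1/2})$ to the $L^2$ norm of $\alpha_i-\alpha$ on a fixed annulus. Now let $\delta\to0$.
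\end{proof}

For a fixed constant $C$, let $\cK\subset\oM_k$ be the set of $u$ with $\mu_u\le C|x|^{-8}\dd x$ on $|x|>1$. It is compact by Uhlenbeck's theorem, as the curvature is uniformly bounded near $\infty\in S^4$. Let $\cO$ be the countable set of functions
\[
\phi_\omega(u)=\textstyle\int\an{\alpha_u,\omega}\,\dd x,\qquad\phi_\chi(u)=\int\chi\,\dd\mu_u,
\]
where $\omega$ and $\chi$ run through countable dense sets of test forms on $\R^4\setminus\{0\}$ and test functions on $\R^4$. These functions separate points. They are continuous on $\cK$, by the last paragraph of the proof above. They are smooth on each stratum, and
\begin{equation}\label{dphi}
\dd\phi_\chi(v,(v_a))=-2\textstyle\int\an{v,\iota_{\nabla\chi}F_A}\,\dd x+8\pi^2\sum_an_a\dd\chi_{x_a}(v_a).
\end{equation}
Their differentials span $T_u^*$. Indeed, if all of them vanish on $(v,(v_a))$, then $v=0$ by Lemma \ref{orth}, and then $v_a=0$ by \eqref{dphi}.

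\begin{prop}\label{crit}
Let $u:U\to\cK$ satisfy $\phi\circ u\in W^{1,2}(U)$ for all $\phi\in\cO$. Then there are measurable $\partial_ju\in T_u$ with $\partial_j(\phi\circ u)=\dd\phi(\partial_ju)$ almost everywhere, for all $\phi\in\cO$. If $|\partial u|\in L^2$, then $u$ is of class $W^{1,2}$.
\end{prop}

\begin{proof}
Partition the strata into countably many Borel sets $Q$, each relatively compact in a chart whose coordinates $\phi^Q=(\phi_1,\dots,\phi_d)$ belong to $\cO$. On $u^{-1}(Q)$ define $\partial_ju$ by $\dd\phi^Q(\partial_ju)=\partial_j(\phi^Q\circ u)$. Let $f$ be smooth on each stratum. Near $Q$ in its stratum we can write $f=f_Q\circ\phi^Q$ with $f_Q\in C_c^\infty(\R^d)$. On $u^{-1}(Q)$ the Sobolev function $g_Q=f_Q\circ\phi^Q\circ u$ equals $f\circ u$, and $\partial_jg_Q=\dd f(\partial_ju)$. Derivatives of Sobolev functions agree almost everywhere on the set where the functions agree. Taking $f\in\cO$ proves the first claim.

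Now let $f$ be a smooth invariant function on $\VV$. The functions in $\cO$ embed the compact set $\cK$ in $\R^{\cO}$. So on almost every coordinate line we can change $u$ on a null set to make it continuous, with all $\phi\circ u$, and hence all $g_Q$, absolutely continuous. For an interval $J$ in such a line, the length of the interval $f(u(J))$ is at most
\[
\textstyle\sum_Q\bigl|g_Q(J\cap u^{-1}(Q))\bigr|\le\sum_Q\int_{J\cap u^{-1}(Q)}|\partial_jg_Q|\le C\int_J|\partial_ju| .
\]
Thus $f\circ u$ is absolutely continuous on almost every coordinate line, with derivative $\dd f(\partial_ju)\in L^2(U)$.
\end{proof}

\subsection{Regularity}

\begin{thm}\label{reg}
Let $u$ be a Fueter section of $\fM_k$. Suppose that, locally on $Y$, all smooth compactly supported $\psi\ge0$ satisfy
\begin{equation}\label{boch}
c\int\psi|\nabla u|^2\le\int|u|^2\Delta\psi+C\int\bigl(\psi+|\nabla\psi|\bigr).
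\end{equation}
Then $u$ agrees almost everywhere with a H\"older continuous section, which is smooth on the dense open set where it lies locally in one stratum.
\end{thm}

The idea is to replace $|u|^2$ in \eqref{boch} by something like the squared distance from an arbitrary point. The next lemma lets us do this up to a divergence-free term.

\begin{lem}\label{slice}
Let a compact Lie group $K$ act orthogonally and $\HH$-linearly on $\VV$, and define $Z$ by \eqref{defZ}. Let $p_\nu\in\VV$ be any sequence, and $d_\nu=\dist(\cdot,Kp_\nu)$. After passing to a subsequence, there are a constant $C$ and smooth invariant functions $h_\nu,f_{\nu,I}$ on $\VV$, with $f_{\nu,I}$ linear in $I\in\im\HH$, such that the following hold for $|I|\le1$. Here $\eta_{\nu,I}(v)=\an{\Phi,Iv}-\dd f_{\nu,I}(v)$ for $v\in T_\Phi\VV$.
\begin{itemize}
\item[{\bf(i)}] $0\le h_\nu\le C(1+d_\nu^2)$ and $|f_{\nu,I}(\Phi)|\le C(1+|\Phi|^2+|p_\nu|^2)$.
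\item[{\bf(ii)}] If $\Phi\in Z$ and $v\perp\mathfrak k\Phi$, then $|\dd h_\nu(v)|+|\eta_{\nu,I}(v)|\le C(1+d_\nu)|v|$.
\item[{\bf(iii)}] For each $L$ there are $\epsilon_\nu\to0$ such that, for each $\Phi\in Z$ with $d_\nu(\Phi)\le L$, some $w\in\VV$ with $|w|\le C(1+L)$ satisfies
\[
|\dd h_\nu(v)-\an{w,v}|+|\eta_{\nu,I}(v)-\an{w,Iv}|\le\epsilon_\nu|v|\quad\text{for all $I$ and all }v\perp\mathfrak k\Phi .
\]
\end{itemize}
\end{lem}

\begin{proof}
By induction on the dimension and the number of components, we may assume the lemma for proper closed subgroups of $K$. Let $p_\nu'$ be the projection of $p_\nu$ to the fixed space $\VV^K$. Translation by $p_\nu'$ preserves $Z$, and changes $\an{\Phi,Iv}$ by the differential of the invariant function $\an{p'_\nu,I\Phi}$. So we may assume $p_\nu\perp\VV^K$. If $p_\nu$ is bounded, take $h_\nu=\frac12|\Phi|^2$, $f_{\nu,I}=0$ and $w=\Phi$.

Otherwise we may assume that $t_\nu=|p_\nu|\to\infty$ and $p_\nu/t_\nu\to p$. The stabilizer $K'$ of $p$ is a proper subgroup. Let $\mathcal S=(\mathfrak kp)^\perp$. By the slice theorem, for small $\delta$ the tube of radius $\delta t_\nu$ about $t_\nu Kp$ is $K\times_{K'}\mathcal S_\nu$, where $\mathcal S_\nu=\mathcal S\cap B_{\delta t_\nu}(t_\nu p)$. Moving $p_\nu$ in its orbit we arrange $p_\nu\in\mathcal S_\nu$. Since the local projection to the slice is Lipschitz, $\dist(\cdot,K'p_\nu)\le Cd_\nu$ on $\mathcal S_\nu$.

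Apply the lemma to $K'$, $\VV$ and $p_\nu$; the set \eqref{defZ} for $K'$ contains $Z$. Restrict the resulting functions to $\mathcal S_\nu$ and extend them $K$-invariantly to the tube. Then multiply by an invariant cutoff with gradient $O(t_\nu^{-1})$, equal to $1$ on the tube of half the radius. This defines $h_\nu,f_{\nu,I}$, and (i) holds.

Let $\Phi\in Z\cap\mathcal S_\nu$ and $v\perp\mathfrak k\Phi$. The subspace $(\mathfrak k')^\perp\Phi$ is within $O(|\Phi/t_\nu-p|)$ of $\mathcal S^\perp$. Project $v$ to $\mathcal S$ along this subspace, and then remove the component in $\mathfrak k'\Phi\subset\mathcal S$. We get $v'\in\mathcal S$ with
\[
v'\perp\mathfrak k'\Phi,\qquad v-v'\in\mathfrak k\Phi,\qquad|v-v'|\le C|\Phi/t_\nu-p|\,|v| .
\]
The forms $\dd h_\nu$ and $\eta_{\nu,I}$ vanish on $\mathfrak k\Phi$, because $\Phi\in Z$. So before cutting off, their values on $v$ are the values on $v'$ of the forms for $K'$. This gives (iii), since $|\Phi/t_\nu-p|\to0$ where $d_\nu\le L$. It also gives (ii) where the cutoff is $1$. Elsewhere $|\Phi|+t_\nu\le Cd_\nu$, so by (i) the additional terms are $O(d_\nu|v|)$.
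\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Work in an adapted local frame. Mollifying $\dist(\cdot,Kp)$ shows that $\dist(u,[p])$ is a Sobolev function with gradient at most $|\partial u|$, for each $p\in\VV$. Using a countable dense set of $p$, we deduce that on any ball $\dist(u(y),u(y'))\le C(\mathcal I(y)+\mathcal I(y'))$ almost everywhere, where $\mathcal I$ is the Riesz potential of order one of $|\partial u|$ on that ball. Hence the Sobolev--Poincar\'e inequality and Morrey's lemma hold for $u$.

Put $\mathcal E(y,R)=R^{2-q}\int_{B_R(y)}|\partial u|^2+R^{1/2}$. We claim that, for $y$ in a compact set, there is $\theta>0$ such that each $R\le\theta$ admits $R'\in[\theta R,R/2]$ with $\mathcal E(y,R')\le\frac12\mathcal E(y,R)$. By iteration $\mathcal E(y,R)$ is then bounded by a constant times a positive power of $R$, and Morrey's lemma gives H\"older continuity.

If the claim fails, there are $y_\nu$ and $R_\nu\to0$ with $\mathcal E(y_\nu,sR_\nu)>\frac12\mathcal E(y_\nu,R_\nu)$ for all $s\in[1/\nu,1/2]$. Put $\sigma_\nu^2=\mathcal E(y_\nu,R_\nu)\ge R_\nu^{1/2}$, and define $u_\nu(z)=\sigma_\nu^{-1}u(\exp_{y_\nu}R_\nu z)$ on the unit ball of $\R^q$. A subsequence of $|\partial u_\nu|^2\dd z$ converges to a finite measure $\varsigma$, with
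\begin{equation}\label{dens}
\varsigma(\bar B_s)\ge\tfrac14s^{q-2}\qquad\text{for }0<s\le\tfrac1{16}.
\end{equation}
We have $|u_\nu|\le C\sigma_\nu^{-1}$. By \eqref{fueter}, the vector $G_\nu=\sum_jI_j\partial_ju_\nu$ satisfies $|G_\nu|\le CR_\nu(|\partial u_\nu|+\sigma_\nu^{-1})$. So $(1+|u_\nu|)|G_\nu|\to0$ in $L^1$. For each test function $\psi\ge0$, \eqref{boch} becomes
\begin{equation}\label{boch2}
c\textstyle\int\psi|\partial u_\nu|^2\le\int|u_\nu|^2\Delta\psi+O(R_\nu\sigma_\nu^{-2})
\end{equation}
in the flat metric, and the error tends to zero. As $q\le4$, there are $p_\nu$ such that $d_\nu(u_\nu)$ is bounded in $L^4$. Apply Lemma \ref{slice} to these $p_\nu$.

For $j\ne l$ the quaternion $I_{jl}=I_j^*I_l$ is imaginary and antisymmetric in $j,l$. So the vector field with components $\sum_{l\ne j}\partial_l(f_{\nu,I_{jl}}\circ u_\nu)$ is divergence-free. Represent $u_\nu(z)$ by $\Phi\in Z$ and $\partial_ju_\nu(z)$ by $v_j\perp\mathfrak k\Phi$. As $v_j+\sum_{l\ne j}I_{jl}v_l=I_j^*G_\nu$, we have
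\begin{align*}
\Xi_j&:=\partial_j\bigl(\tfrac12|u_\nu|^2-h_\nu\circ u_\nu\bigr)+\textstyle\sum_{l\ne j}\partial_l(f_{\nu,I_{jl}}\circ u_\nu)\\
&\phantom{:}=\an{\Phi,I_j^*G_\nu}-\dd h_\nu(v_j)-\textstyle\sum_{l\ne j}\eta_{\nu,I_{jl}}(v_l).
\end{align*}
Let $L\ge1$. Where $d_\nu\le L$, part (iii) of the lemma gives $\Xi_j=\an{\Phi-w,I_j^*G_\nu}+O(\epsilon_\nu|\partial u_\nu|)$. Where $d_\nu>L$, part (ii) gives $|\Xi_j|\le|\Phi||G_\nu|+CL^{-1}d_\nu^2|\partial u_\nu|$. Letting $\nu\to\infty$ and then $L\to\infty$ shows that $\Xi\to0$ in $L^1$. So we may replace $|u_\nu|^2$ by $2h_\nu\circ u_\nu$ in \eqref{boch2}, with error $o(1)$.

By (i), a subsequence of $h_\nu\circ u_\nu$ converges weakly in $L^2$ to some $h\ge0$, and $2\Delta h\ge c\varsigma$. By \eqref{dens}, the mean of $h$ over the sphere of radius $s$ has derivative at least $c/s$ for small $s$. It therefore tends to $-\infty$ as $s\to0$. This contradicts $h\ge0$, and proves the claim.

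Now $u$ is continuous, so the preimages of the strata partition $Y$ into finitely many locally closed sets. The union of their interiors is dense. There $u$ is a $W^{1,2}$ solution of a quasilinear first order elliptic system, whose coefficients are smooth functions of $y$ and $u$, and so are H\"older continuous. It is smooth by $L^p$ and Schauder theory.
\end{proof}

\section{Bubbling}\label{s4}
\renewcommand\thesubsection{\thesection(\Alph{subsection})}
\renewcommand\thesubsubsection{\thesection(\Alph{subsection})(\roman{subsubsection})}

We now carry out steps (A)--(D) of \S\ref{s1}.

\subsection{The curvature estimate on the neck}

\begin{prop}\label{neck}
There are $\varepsilon,\rho_0>0$ and a $C^\infty$ neighbourhood $\mathcal U$ of $(\Om,Y)$ with the following property. Let $(\Om',Y')\in\mathcal U$, let $r=\dist(\cdot,Y')$, and let $0<\la<\rho\le\rho_0$. If a rank $m$ instanton for $\Om'$ satisfies $r^2|F|\le\varepsilon$ on $\{\la\le r\le\rho\}$, then on this set
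\[
|F|\le C\bigl(1+\la^2r^{-4}\bigr).
\]
The constant $C$ may depend on $\rho$, but not on $\la,\Om',Y'$ or the instanton.
\end{prop}

We first prove the estimate with weaker exponents, then use this to find a good frame, and finally improve the exponents. The key observation is that in coordinates $(y,x)\in\R^q\times\R^4$ every $(q+1)$-form can be written as $\theta=\sum_a\dd x_a\wedge\theta_a$, with $\theta_a$ linear in $\theta$. So $\theta$ can be made to vanish at $x=0$ by subtracting an exact form:
\begin{equation}\label{trick}
\theta-\dd\bigl(\textstyle\sum_ax_a\theta_a\bigr)=-\sum_ax_a\,\dd\theta_a .
\end{equation}

\subsubsection{A weaker estimate}

\begin{lem}\label{liou}
Let $\omega$ be a closed $2$-form on $\R^q\times(\R^4\setminus\{0\})$ with values in $\mathfrak g\subset\Lambda^2\R^n$. If $|\omega|\le|x|^{-7/2}+|x|^{-1/2}$, then $\omega=0$.
\end{lem}

\begin{proof}
The form $\omega$ is locally integrable on $\R^n$. Let $\theta$ be a test $(q+1)$-form on $\R^n$. In computing $\int\omega\wedge\dd\theta$ we may assume $\theta=O(|x|)$, by \eqref{trick}. The integral over $|x|\ge\sigma$ is then a boundary term of size $O(\sigma^{1/2})$. So $\dd\omega=0$ on $\R^n$ as a distribution. Since $*\omega=-\omega\wedge\Om$, also $\dd^*\omega=0$. Thus the coefficients of $\omega$ are harmonic on $\R^n$. Their averages over large balls tend to zero, so they vanish.
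\end{proof}

We claim that for suitable $\varepsilon,\rho_0,\mathcal U$ the hypothesis of Proposition \ref{neck} implies
\[
r^2|F|\le w(r):=(\la/r)^{3/2}+(r/\rho)^{3/2}.
\]
If not, there is a sequence of counterexamples with $\varepsilon,\rho\to0$ and $(\Om',Y')\to(\Om,Y)$. Choose $p$ maximizing $r^2|F|/w(r)$, and put $s=r(p)$ and $a=s^2|F(p)|$. Then $w(s)<a\le\varepsilon$, so $\la/s\to0$ and $s/\rho\to0$. Magnify by $s^{-1}$ about $p$. The necks converge to the flat, simply connected space $\R^q\times(\R^4\setminus\{0\})$, and the rescaled curvature satisfies $|F|\le a(r^{-7/2}+r^{-1/2})$ and $|F(p)|=a$. As $a\to0$, by \cite{Uhl1} a subsequence of the connections converges locally smoothly up to gauge to the trivial one. The forms $F/a$ solve linear elliptic systems, so a subsequence converges smoothly to a nonzero form. Its matrix entries contradict Lemma \ref{liou}.

This proves the claim. From now on constants may depend on $\rho$, so that
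\begin{equation}\label{weak}
|F|\le CM(r),\qquad M(r)=\la^{3/2}r^{-7/2}+r^{-1/2}.
\end{equation}
We may assume that $\la$ is small compared with $\rho^2$, as otherwise Proposition \ref{neck} is trivial.

\subsubsection{A frame on the neck}

Use normal coordinates $z=(y,x)$, with $r=|x|$, over a ball $U\subset Y'$ of radius $\rho$. We construct a frame over $U\times\{\la\le r\le\rho\}$, bounded and with bounded inverse, in which the connection form satisfies
\begin{equation}\label{frame}
|\alpha|\le C\bigl(1+\la^{3/2}r^{-5/2}\bigr).
\end{equation}
We use repeatedly that if a frame is extended by parallel transport along a family of paths, then its covariant derivative across the family changes by an integral of the curvature.

Put $r_*=\la^{1/2}$ and fix $x_0\in S^3$. Over $U\times\{\rho x_0\}$ the curvature is bounded, so there is a unitary frame with bounded derivative. Transport it radially to $U\times\{r_*x_0\}$. The derivative stays bounded, as $\int_{r_*}^\rho M\,\dd r\le C$.

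Cover $S^3$ by two closed discs with overlapping interiors. Extend the frame over each disc in $U\times r_*S^3$ by transport along a fixed smooth family of paths starting at $x_0$. The two extensions differ by $O(r_*^2M(r_*))=O(\la^{3/4})$, so we can patch them by a partition of unity. The result is within $O(\la^{3/4})$ of a unitary frame. Its $y$-derivative is bounded, and its derivative per unit angle is $O(\la^{3/4})$.

Finally, transport radially in both directions. At radius $r$ the derivative per unit angle is at most $C\la^{3/4}+C|\int_{r_*}^rtM(t)\dd t|\le Cr^2M(r)$, and the $y$-derivative is at most $C+C|\int_{r_*}^rM(t)\dd t|$. This proves \eqref{frame}.

\subsubsection{The sharp estimate}

\begin{proof}[Proof of Proposition \ref{neck}]
It suffices to treat a point $p=(y_p,x_p)$ over the centre of $U$ with $s=r(p)\in[4\la,\rho/4]$. In the frame above, put $\tilde F=\zeta F$, where $\zeta$ is a standard cutoff with $\zeta=0$ for $r\le\la$ and $\zeta=1$ for $r\ge2\la$. By the Bianchi identity, \eqref{weak} and \eqref{frame},
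\begin{equation}\label{dF2}
|\dd\tilde F|\le C\bigl(\la^3r^{-6}+M(r)\bigr).
\end{equation}

Freeze the coefficients of $\Om'$ at $p$, and use the resulting constant $\Om_p$, $*$, $\dd^*$ and $S$. Then $|(1+S)\tilde F|\le C|z-p||\tilde F|$. Let $\Gamma$ be the fundamental solution of $\dd\dd^*+\dd^*\dd$ with pole $p$, cut off at distance comparable to $\rho$ inside the chart. For a constant unit 2-form $\omega$ we have, with $L^2$ pairings on the right,
\[
\an{\tilde F(p),\omega}=\an{\dd\tilde F,\dd(\Gamma\omega)}+\an{\tilde F,\dd\dd^*(\Gamma\omega)}+O\bigl(\|\tilde F\|_{L^1}\bigr).
\]
In the second term write $\tilde F=(1+S)\tilde F-*(\tilde F\wedge\Om_p)$, and integrate the last part by parts. As $(1+S)\tilde F$ vanishes at $p$, we get
\[
\an{\tilde F(p),\omega}=\int\dd\tilde F\wedge\theta+O\Bigl(\int|z-p|^{1-n}|\tilde F|\Bigr),
\]
where $\theta=\pm*\dd(\Gamma\omega)\pm\Om_p\wedge\dd^*(\Gamma\omega)$. This is a compactly supported $(q+1)$-form with $|\theta|\le C|z-p|^{1-n}$ and $|\nabla\theta|\le C|z-p|^{-n}$.

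Let $\chi(r)$ be a standard cutoff equal to $1$ for $r\le s/4$ and $0$ for $r\ge s/2$. Since $\dd\tilde F$ is closed, we may replace $\theta$ by $\theta'=\theta-\dd(\chi\sum x_a\theta_a)$. Then $|\theta'|\le C|z-p|^{1-n}$ everywhere, and by \eqref{trick} $|\theta'|\le Cr|z-p|^{-n}$ for $r\le s/4$. Integrating first in $y$ and using \eqref{dF2} gives
\begin{align*}
|F(p)|&\le C\int_{\la\le|x|\le\rho}\Bigl(\min(1,r/s)\,\la^3r^{-6}+M(r)\Bigr)|x-x_p|^{-3}\,\dd x\\
&\le C\bigl(\la^2s^{-4}+\la^{3/2}s^{-5/2}+1\bigr).
\end{align*}
The middle term is at most $(\la^2s^{-4})^{3/4}\le1+\la^2s^{-4}$.
\end{proof}

\subsubsection{The scale of the bubble}

Return to Definition \ref{d11}. Fix $\rho\le\rho_0$ such that $\rho^2|F_A|<\varepsilon/2$ within distance $2\rho$ of $Y$. For small $\kappa\in\Ker D$, let $r$ be the distance from $Y_i(\kappa)$ in the metric of $\Om_i$, and define
\[
\la_i(\kappa)=\sup\bigl\{r(p):r(p)\le\rho,\ r^2|F_{A_i}|(p)>\varepsilon\bigr\}.
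\]
For large $i$ this set is not empty. Otherwise Proposition \ref{neck} with $\la\to0$ would bound $F_{A_i}$ near $Y$, contrary to Definition \ref{d11}(iii). As $F_{A_i}$ is smooth, $\la_i(\kappa)$ therefore has a positive lower bound for each fixed $i$.

If $\kappa_i\to0$, then $\la_i(\kappa_i)\to0$ by Definition \ref{d11}(ii). So Proposition \ref{neck} applies with $\la=\la_i(\kappa_i)$, and $r^2|F_{A_i}|=\varepsilon$ at some point with $r=\la$.

\subsection{Energy estimates at scale \texorpdfstring{$\la$}{lambda}}\label{s4B}

Fix any sequence $\kappa_i\to0$. Write $Y_i=Y_i(\kappa_i)$, $\la=\la_i(\kappa_i)$ and $F=F_{A_i}$. Let $\fe\in(\im D)^\perp$ be the defect of $Y_i$, and $\|\fe\|\to0$ its $C^1$ norm. We pass to subsequences freely.

Identify $Y_i$ with $Y$, and its normal bundle with $N$ by isometries converging smoothly to the identity. The normal exponential map of $Y_i$ then gives coordinates $(y,x)\in N$ with $r=|x|$ and projection $\pi$ to $Y$. Integrals over $X$ are taken over the tube
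\[
\cT=\{r\le\la^{1/2}\}.
\]
By Proposition \ref{neck}, $F$ is bounded for $\frac12\la^{1/2}\le r\le\rho$. Let $V$ be the tangent bundle of the fibres, $F_V=F|_V$, and $e_j$ the horizontal lifts for a fixed metric connection on $N$. Put
\[
\tau=\textstyle\sum_j|\iota_{e_j}F|^2,\qquad\mathsf m=\la^{-2}\bigl((r^2+\la^2)|F|^2+1\bigr)\vol|_{\cT}.
\]
Using Proposition \ref{std}(i) for $r\le\la$ and Proposition \ref{neck} for $r\ge\la$, we get
\begin{equation}\label{morrey}
\mathsf m\bigl(\pi^{-1}B_t(y)\bigr)\le Ct^q\qquad\text{for }t\ge\la,\ y\in Y .
\end{equation}

\subsubsection{The instanton equation in the tube}

The $\Om_i$-calibrated plane nearest to the horizontal one is spanned by vectors $e_j+s(e_j)$, where $s$ converges smoothly to the map $s$ of \S\ref{s22}. At $x=0$ it describes the same pair of planes as the defect, with their roles exchanged. So on $\cT$, by \eqref{defb},
\[
|s|\le C(r+\|\fe\|),\qquad\gamma(s)=-\fe-b(x)+o(1)(r+\|\fe\|).
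\]
Put $\mathcal R=\tau^{1/2}+(r+\|\fe\|)|F|$. The contraction of $F$ with $e_j+s(e_j)$ is $O(\mathcal R)$. Apply \eqref{alg1} to the calibrated plane. Its orthogonal complement is within $O(r+\|\fe\|)$ of $V$, and its map $\gamma$ is within $o(1)$ of that of $Y$. Using \eqref{alg2} to move $I_j$ inside the contraction with $s(e_j)$, we obtain
\begin{equation}\label{eqn}
|F_V^+|\le C\mathcal R,\qquad\textstyle\sum_jI_j(\iota_{e_j}F)|_V=\iota_{\fe+b(x)}F_V+o(1)\mathcal R .
\end{equation}

\subsubsection{The framing and the charge}\label{s4frame}

On $\{r=\rho\}$ identify $E_i$ with $E$ by Definition \ref{d11}(ii). Identify $E$ with $\pi^*(E|_Y)$ by $A$-parallel transport, along rays to $Y_i$ and then to $Y$. Extend the resulting isomorphism $E_i\cong\pi^*(E|_Y)$ to $0<r\le\rho$ by radial transport for $A_i$. This is the radial gauge in Theorem \ref{main}(b).

Write $A_i=\pi^*B+\alpha+\xi$, with $\alpha$ vertical and $\xi$ horizontal. For fixed $\sigma$, we have $|\alpha|+|\xi|\le C\sigma+o(1)$ on $r=\sigma$, since $A_i\to A$ there and $A$ is smooth across $Y$. Integrate the bounded curvature from $r=\sigma$ to $r=\la^{1/2}$, and then let $\sigma\to0$. This gives
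\begin{equation}\label{bdry}
\textstyle\sup_{\partial\cT}\bigl(r|\alpha|+|\xi|\bigr)\to0 .
\end{equation}
The Chern--Simons formula now shows that, uniformly in $y$,
\begin{equation}\label{charge}
\textstyle\int_{\cT\cap\pi^{-1}(y)}\bigl(|F_V|^2-2|F_V^+|^2\bigr)=8\pi^2k+o(1).
\end{equation}
The integer $k$ is the degree of the framing. It is independent of $y$ as $Y$ is connected. It is bounded by Definition \ref{d11}(i), so we may take it to be independent of $i$.

\subsubsection{The weighted inequality}

Let $h=\frac12r^2\chi(\la^{-1/2}r)$, where $0\le\chi\le1$ is a cutoff equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$.

\begin{prop}\label{weight}
For every smooth $\psi\ge0$,
\[
c\int\psi\tau\le\int h\an{T,\Hess\psi}+C\int\Bigl(\la^2|\nabla\psi|+\bigl(\la^2+\la\|\fe\|\bigr)\psi\Bigr)\dd\mathsf m .
\]
\end{prop}

\begin{proof}
Put $\eta=\iota_{\nabla h}\Om_i$. By Lemma \ref{stress} it suffices to prove that on $\cT$
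\begin{equation}\label{point}
\dd\eta\wedge\Theta\ge\bigl(c\tau-C(r^2+r\|\fe\|)|F|^2-C\bigr)\vol .
\end{equation}
For $r\ge\frac12\la^{1/2}$ this holds because $\dd\eta$ and $F$ are bounded. So suppose $h=\frac12r^2$. The horizontal plane is within $O(r)$ of $V^\perp$, so in proving \eqref{point} we may define $\tau$ by an orthonormal frame of $V^\perp$.

Let $\nu_a$ be an orthonormal frame of $V$. As $\Hess h$ is the projection to $V$ up to $O(r)$, we have $\dd\eta=\sum_a\nu_a\wedge\iota_{\nu_a}\Om_i+\varrho$ with $\varrho=O(r)$. By \eqref{Tform}, the first term contributes $\sum_aT(\nu_a,\nu_a)=2\tau$. The form $\Theta$ is purely vertical up to $O(|F|\tau^{1/2})$, so
\[
|\varrho\wedge\Theta|\le C\,\bigl|\varrho|_{V^\perp}\bigr|\,|F|^2+Cr|F|\tau^{1/2}.
\]
It remains to show that $\varrho|_{V^\perp}=\dd\eta|_{V^\perp}$ is $O(r^2+r\|\fe\|)$.

In local coordinates $\eta=\sum x_a\eta_a$, where $\eta_a=\iota_{\partial/\partial x_a}\Om_i$. If $H$ is calibrated and $v\perp H$, then $\iota_v\Om_i|_H=0$, because $H$ maximizes $\Om_i$. As the defect is a defining function for the calibrated planes, the pullback of $\eta_a$ to $Y_i$ is $O(\|\fe\|)$ in $C^1$. So $\eta_a$ and $\dd\eta_a$ are $O(r+\|\fe\|)$ on $V^\perp$. Since $\dd x_a=O(r)$ on $V^\perp$, the formula $\dd\eta=\sum(\dd x_a\wedge\eta_a+x_a\dd\eta_a)$ gives the bound.
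\end{proof}

\subsubsection{Three choices of weight}

\begin{prop}\label{upper}
We have $k\ge1$, $\|\fe\|\le C\la$ and $\int(\tau+|F_V^+|^2)\le C\la^2$. The measures $|F|^2\vol|_{\cT}$ converge to $8\pi^2k\,\vol_Y$.
\end{prop}

\begin{proof}
Taking $\psi=1$ in Proposition \ref{weight} gives $\int\tau\le C(\la^2+\la\|\fe\|)$. Hence $\int\mathcal R^2\to0$, and \eqref{eqn} and \eqref{charge} give the last assertion. If $k=0$, then Proposition \ref{std}(ii) on balls of a small fixed radius would bound $F$ near $Y$. So $k\ge1$.

By \eqref{alg2} and \eqref{eqn},
\[
\textstyle\int|\fe(y)|^2|F|^2\le C\int(\tau+r^2|F|^2)+o(1)\|\fe\|^2\le C(\la^2+\la\|\fe\|)+o(1)\|\fe\|^2 .
\]
The left side is at least $c\|\fe\|^2$, because $k\ge1$ and $\fe$ lies in a fixed finite-dimensional space. Thus $\|\fe\|\le C\la$, and the remaining bound follows.
\end{proof}

\begin{prop}\label{lower}
$\int r^2|F|^2\ge c\la^2$ for large $i$.
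\end{prop}

\begin{proof}
Choose $p$ with $r(p)=\la$ and $\la^2|F(p)|=\varepsilon$. By Proposition \ref{std}(ii), $\int_{B_{\la/2}(p)}|F|^2\ge c\la^q$. Put $d=\dist(\cdot,p)$ and $\sigma=(d^2+\la^2)^{1/2}$. Then
\[
\Hess\sigma^{2-q}=(2-q)\sigma^{-q}g+q(q-2)\sigma^{-q-2}d^2\,\nabla d\otimes\nabla d+O(\sigma^{2-q}),
\]
where $g$ is the metric. As $\tr T=q|F|^2$ and $T\le|F|^2g$, it follows that
\[
\an{T,\Hess\sigma^{2-q}}\le\bigl(-q(q-2)\la^2\sigma^{-q-2}+C\sigma^{2-q}\bigr)|F|^2 .
\]
Apply Proposition \ref{weight} with $\psi=\chi(d/\delta)\sigma^{2-q}$, for a small fixed $\delta$. Discard the term in $\tau$, and keep the negative term above only on $B_{\la/2}(p)$, where $h\ge\la^2/8$. We get
\[
c\la^2\le C\la^2\int_{d\le\delta}\sigma^{1-q}\,\dd\mathsf m+C_\delta\int r^2|F|^2,
\]
with $c,C$ independent of $\delta$. By \eqref{morrey} the first integral is at most $C\delta$. Choosing $\delta$ small proves the result.
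\end{proof}

Lastly, let $\psi\ge0$ be a fixed function on $Y$, pulled back to $\cT$. By \eqref{alg2}, $T=|F|^2g|_{V^\perp}+O(|F|\mathcal R)$. Also $\int r^2|F|\mathcal R\le\la^{1/2}\|rF\|_{L^2}\|\mathcal R\|_{L^2}=o(\la^2)$. So Proposition \ref{weight} and \eqref{morrey} give
\begin{equation}\label{preboch}
c\la^{-2}\int\psi\tau\le\la^{-2}\int h|F|^2\,\Delta_Y\psi+C\int_Y\bigl(\psi+|\nabla\psi|\bigr)+o(1).
\end{equation}

\subsection{The choice of \texorpdfstring{$Y_i$}{Yi}}

\subsubsection{The limiting measure}

Work over a small ball $U\subset Y$, with an adapted frame of $TY\oplus N$ and a unitary frame of $E|_Y$. Since \S\ref{s4B} and \eqref{fueter} allow any metric connection on $N$, we take it to be trivial over $U$. Write $\partial_j$ for differentiation along $e_j$.

Pull $A_i$ back by $(y,x)\mapsto(y,\la x)$ to $U\times\{|x|\le\la^{-1/2}\}$. In the gauge of \S\ref{s4frame} it has vertical part $\alpha^i$ and horizontal components $B_j+\xi^i_j$. Its vertical and mixed curvatures are
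\begin{equation}\label{curv}
f^i=\dd\alpha^i+\alpha^i\wedge\alpha^i,\qquad\beta^i_j=\partial_j\alpha^i-\dd_{\alpha^i}(B_j+\xi^i_j),
\end{equation}
where $\dd$ is now the derivative in $x$. We use the product metric on $U\times\R^4$. Propositions \ref{neck} and \ref{upper} and equation \eqref{eqn} become
\begin{gather}
\|f^i\|_{L^2}+\|\beta^i\|_{L^2}\le C,\quad\|(f^i)^+\|_{L^2}\le C\la,\quad|f^i|\le C|x|^{-4}\text{ for }|x|\ge1,\label{bounds}\\
\textstyle\sum_jI_j\beta^i_j-\iota_{\fe/\la+b(x)}f^i\to0\quad\text{in }L^2.\label{eqn2}
\end{gather}

For a subsequence, $\fe/\la\to\bar\fe\in(\im D)^\perp$, and the measures $|f^i|^2\dd y\,\dd x$ converge to a measure $\mu$ defined on all of $N$. By \eqref{charge} and \eqref{bounds}, $\mu=\dd y\otimes\mu_y$, where $\mu_y$ has mass $8\pi^2k$. The second moments also converge, so Proposition \ref{lower} gives
\begin{equation}\label{nonzero}
\textstyle\int_N|x|^2\,\dd\mu>0 .
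\end{equation}

Define vertical vector fields $J^i_j$ by $\an{J_j^i,v}=-2\an{\beta^i_j,\iota_v(f^i)^-}$. Then $|J_j^i|\le\sqrt2\,|\beta^i_j||f^i|$. By Cauchy--Schwarz, a subsequence converges as measures to $w_j\mu$, where $w_j\in L^2(\mu)$ and
\begin{equation}\label{lsc}
\textstyle\int\psi|w|^2\,\dd\mu\le2\liminf\int\psi|\beta^i|^2\qquad\text{for }0\le\psi\in C_c(U).
\end{equation}
The identity $\dd\Theta=0$ gives $\partial_j\tr(f^i\wedge f^i)=2\,\dd\tr(\beta^i_j\wedge f^i)$. In the limit,
\begin{equation}\label{cont}
\textstyle\partial_j\int\chi\,\dd\mu_y=\int\dd\chi(w_j)\,\dd\mu_y\qquad\text{weakly on $U$, for }\chi\in C_c^\infty(\R^4).
\end{equation}
Pairing \eqref{eqn2} with $\iota_v(f^i)^-$ and using \eqref{alg2} gives
\begin{equation}\label{weq}
\textstyle\sum_jI_jw_j+b(x)+\bar\fe=0\qquad\mu\text{-almost everywhere}.
\end{equation}
By the decay of $\mu$, equation \eqref{cont} also holds for linear $\chi$. So the centre of mass $\mathsf c(y)=(8\pi^2k)^{-1}\int x\,\dd\mu_y$ is a weak solution of $D\mathsf c+\bar\fe=0$ on $Y$. As $\bar\fe\perp\im D$, we conclude that
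\begin{equation}\label{centre}
\bar\fe=0\qquad\text{and}\qquad\mathsf c\in\Ker D .
\end{equation}

\subsubsection{The limit can be centred}

\begin{prop}\label{centred}
After passing to a subsequence, $\kappa_i\to0$ can be chosen so that $\mathsf c=0$.
\end{prop}

\begin{proof}
We use the usual point-picking argument. For fixed $i$, start from $\kappa=0$. As long as possible, replace $\kappa$ by some $\kappa'$ with $|\kappa'-\kappa|\le\la_i(\kappa)^{1/2}$ and $\la_i(\kappa')<\frac12\la_i(\kappa)$. All these points lie within $4\la_i(0)^{1/2}$ of $0$. The process stops, as $\la_i$ has a positive lower bound. Call the last point $\kappa_i$, so that $\kappa_i\to0$. Let $\la,\mu,\mathsf c$ be the associated data.

By \eqref{centre} we can put $\kappa_i'=\kappa_i+\la\mathsf c$. Let $\la',\mu',r'$ belong to this new sequence. By the choice of $\kappa_i$ we have $\la'\ge\la/2$ for large $i$. By Lemma \ref{kur}, $Y_i(\kappa_i')$ is the normal graph over $Y_i(\kappa_i)$ of $\la\mathsf c+o(\la)$, so $|r'-r|\le C\la$. Hence Proposition \ref{neck} gives $r'^2|F|\le\varepsilon$ for $L\la\le r'\le1/L$, if $L$ is a large constant. For $1/L\le r'\le\rho$ the same inequality follows from Definition \ref{d11}(ii). So $\la'\le L\la$, and we may assume $\la/\la'\to a\in(0,2]$.

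The change of rescaled coordinates converges locally uniformly to $(y,x)\mapsto(y,a(x-\mathsf c(y)))$. Both $\mu$ and $\mu'$ are limits of the images of $|F|^2\vol$. So $\mu'$ is the image of $\mu$ under this map, and it is centred.
\end{proof}

We fix this choice of $Y_i$ and $\la_i$. Theorem \ref{main}(a) now follows from Propositions \ref{neck} and \ref{upper}.

\subsection{The limit is a Fueter section}

\subsubsection{Convergence on almost every fibre}

By Proposition \ref{upper}, for each integer $L$ the function
\[
\textstyle y\longmapsto\|(f^i)^+(y,\cdot)\|_{L^2}^2+\la^{-q}\int_{\cT\cap\pi^{-1}B_{L\la}(y)}\bigl(\tau+|F_V^+|^2\bigr)
\]
tends to zero in $L^1$. Pass to a subsequence such that all these functions tend to zero almost everywhere. Call $y$ \emph{good} if they do so at $y$.

\begin{lem}\label{fibre}
If $y$ is good, every subsequence has a further subsequence for which $\alpha^i(y)\to\alpha_u$ in $L^2_\loc(\R^4\setminus\{0\})$ and $|f^i(y)|^2\dd x\to\mu_u$, for some $u\in\cK$.
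\end{lem}

\begin{proof}
Magnify $X$ by $\la^{-1}$ in all directions about $(y,0)$. We get instantons on sets exhausting $\R^q\times\R^4$, with locally bounded energy by Proposition \ref{std}(i). As $y$ is good, the non-vertical components of $\Theta$ tend to zero in $L^1_\loc$, and so does the difference between its vertical component and $|F|^2$. Since $\Theta$ is closed, any limit of the energy measures is therefore invariant under translations of $\R^q$. So it is the product of Lebesgue measure with a measure on $\R^4$, which is finite by \eqref{bounds}.

Only finitely many atoms of this measure are large enough to prevent the use of Proposition \ref{std}(ii). Hence $f^i(y)$ and its covariant derivatives are locally bounded away from a finite set $\Sigma$. By \cite{Uhl1}, a subsequence of the connections on the fibre converges smoothly up to gauge off $\Sigma$, and the limit is anti-self-dual. By \eqref{bdry}, \eqref{charge} and \eqref{bounds}, Lemma \ref{radial} applies.

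By the Chern--Simons formula, $\tr(f^i\wedge f^i)$ loses an integer multiple of $8\pi^2$ at each point of $\Sigma$. As $(f^i)^+(y)\to0$ in $L^2$, the same is true of $|f^i(y)|^2$, and the integers are non-negative. By \eqref{charge} and the decay in \eqref{bounds}, the total charge is $k$, and the limit lies in $\cK$ for a suitable constant.
\end{proof}

In radial gauge $\partial\xi^i_j/\partial|x|$ is minus the radial component of $\beta^i_j$. By \eqref{bdry} and Hardy's inequality along rays, $\xi_j^i$ is the sum of a term tending uniformly to zero and a term bounded in $L^2(|x|^{-2}\dd y\,\dd x)$. By \eqref{radform}, \eqref{charge} and \eqref{bounds}, on each fixed annulus in $\R^4$ we have
\begin{equation}\label{ui}
\|\alpha^i(y)\|_{L^2}^2\le C\bigl(1+\|(f^i)^+(y,\cdot)\|_{L^2}^2\bigr).
\end{equation}
So \eqref{curv} shows that $y\mapsto\int\an{\alpha^i,\omega}\dd x$ is bounded in $W^{1,1}(U)$ for each test form $\omega$. The same holds for $y\mapsto\int\chi\tr(f^i\wedge f^i)$, since $\dd\Theta=0$.

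Pass to a subsequence for which these functions converge in $L^1$ and almost everywhere, for all $\omega,\chi$ used to define $\cO$. As $\cO$ separates points, for almost every $y$ the limit $u(y)$ in Lemma \ref{fibre} is unique, so the whole sequence converges to it. Moreover $\mu_y=\mu_{u(y)}$. The gauge of \S\ref{s4frame} is global, so using finitely many balls $U$ we obtain a measurable section $u$ of $\fM_k$. This proves Theorem \ref{main}(b). Part (d) follows from Proposition \ref{centred}, \eqref{nonzero} and \eqref{moment}.

\subsubsection{The derivative of the limit}

Write $\alpha=\alpha_{u(y)}$, and let $f$ be its curvature. The right side of \eqref{ui} is uniformly integrable, so $\alpha^i\to\alpha$ strongly in $L^2_\loc(U\times(\R^4\setminus\{0\}))$. Hence $f^i\to f$ weakly in $L^2$. We may assume that $\beta^i_j\to\beta_j$ and $\xi_j^i\to\xi_j$ weakly in $L^2_\loc$, where $\beta_j$ and $\xi_j/|x|$ lie in $L^2(U\times\R^4)$. Passing to the limit in \eqref{curv} and \eqref{eqn2}, and using $\bar\fe=0$, gives
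\begin{equation}\label{limit}
\partial_j\alpha+[B_j,\alpha]=\beta_j+\dd_\alpha\xi_j,\qquad\textstyle\sum_jI_j\beta_j=\iota_{b(x)}f .
\end{equation}

By \eqref{limit} and \eqref{cont}, $\phi\circ u\in W^{1,2}(U)$ for all $\phi\in\cO$. So Proposition \ref{crit} defines $\partial_ju$ almost everywhere. Write $\nabla_ju=(v,(v_a))\in T_{u(y)}$ for the covariant derivative, which adds the action of $B_j$ on the framing. We claim that for almost every $y$,
\begin{equation}\label{deriv}
v=P\beta_j(y,\cdot),\qquad v_a=w_j(y,x_a).
\end{equation}

Indeed, test the first equation of \eqref{limit} with the forms $\omega$. By Lemma \ref{orth} we get $v+\dd_\alpha\xi=\beta_j+\dd_\alpha\xi_j$ for some $\xi$ with $\xi/|x|\in L^2$. Thus $\dd_\alpha(\xi-\xi_j)=\beta_j-v$ is in $L^2$, and the same lemma gives $v=P\beta_j$.

Next, \eqref{dphi} and \eqref{cont} show that for all test functions $\chi$,
\[
\textstyle-2\int\an{v,\iota_{\nabla\chi}f}\,\dd x+8\pi^2\sum_an_a\dd\chi_{x_a}(v_a)=\int\dd\chi(w_j)\,\dd\mu_y .
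\]
Take $\chi(x)=\delta\chi_0((x-x_a)/\delta)$ and let $\delta\to0$. Only the atom at $x_a$ survives, so $v_a=w_j(y,x_a)$. This proves \eqref{deriv}.

By \eqref{deriv}, \eqref{lsc} and weak lower semicontinuity, for $0\le\psi\in C_c(U)$ we have
\begin{equation}\label{energy}
\textstyle\int\psi|\nabla u|^2\le\int\psi|\beta|^2+\frac12\int\psi|w|^2\dd\mu\le C\liminf\la^{-2}\int\psi\tau .
\end{equation}
So $|\partial u|\in L^2$, and $u$ is of class $W^{1,2}$ by Proposition \ref{crit}. As $P$ commutes with $\HH$, equations \eqref{deriv}, \eqref{limit} and \eqref{weq} give
\[
\textstyle\sum_jI_j\nabla_ju=\bigl(P\iota_{b(x)}f,\,(-b(x_a))_a\bigr)=-b_*u .
\]
This proves Theorem \ref{main}(c).

\subsubsection{Regularity, and the corollaries}

By \eqref{moment} and the convergence of second moments, the first term on the right of \eqref{preboch} tends to $\int|u|^2\Delta_Y\psi$. Together with \eqref{energy} this gives \eqref{boch}. Theorem \ref{reg} now proves part (e), and the proof of Theorem \ref{main} is complete. Corollary \ref{c14} follows at once, using \cite{Uhl1}.

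\begin{proof}[Proof of Corollary \ref{c15}]
For $m=2$ and $k=1$, the centred part of $\fM_1$ is $\operatorname{Re}(\mathbb S\otimes E|_Y)/\{\pm1\}$, and off the vertex \eqref{fueter} is the Dirac equation twisted by $A|_Y$; see \cite[\S6]{DoSe} and \cite[\S4]{Wal1}. So on the non-empty open set $\{u\ne0\}$, the section $u$ is a smooth harmonic spinor with coefficients in a real line bundle. Its derivative is square integrable, and $|u|$ is H\"older continuous on $Y$. These properties imply conditions (1.3) and (1.5) of \cite{Tau2}, and the bound on the dimension of the zero set is \cite[Th.~1.3]{Tau2}.

Finally, let $\mathcal W$ be the Weitzenb\"ock endomorphism. At a maximum of $|u|$ the spinor is smooth and nonzero, and $0\ge\frac12\Delta|u|^2=|\nabla u|^2+\an{\mathcal Wu,u}$. So $\mathcal W$ is not positive definite there.
\end{proof}

\end{document}
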